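\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmBp}{Theorem B'}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator{\dist}{dist}

\title[The dichotomy for Weierstrass-type functions]{A short proof of the dichotomy for Weierstrass-type functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

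\begin{document}

\begin{abstract}
Let $\phi$ be real analytic and $\Z$-periodic, $b\ge2$ an integer and $\lambda\in(1/b,1)$. Ren and Shen proved that the graph of $W(x)=\sum_{n\ge0}\lambda^n\phi(b^nx)$ has Hausdorff dimension $2+\log_b\lambda$ unless $W$ is real analytic, and that for non-constant $\phi$ only finitely many $\lambda$ are exceptional. We give a short self-contained proof, based on martingale convergence and a first order Taylor expansion. It uses no inverse theorem for entropy, no Ledrappier--Young theory, no projection theorem and no quantitative transversality. It also yields a dichotomy for every Lipschitz $\phi$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Hausdorff dimension of the graph of
\begin{equation}\label{eqn:W}
W(x)=W^\phi_{\lambda,b}(x)=\sum_{n=0}^\infty\lambda^n\phi(b^nx),\qquad x\in\R.
\end{equation}
Throughout, $b\ge2$ is an integer, $1/b<\lambda<1$, and $\phi:\R\to\R$ is $\Z$-periodic and Lipschitz. We write
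$$D=2+\log_b\lambda\in(1,2),\qquad \gamma=\frac1{b\lambda}=b^{1-D}<1.$$
Our purpose is to give a simple proof of the following result of Ren and Shen \cite{RS}.

\begin{mainthm}
If $\phi$ is real analytic, then one and only one of the following is true:
\begin{enumerate}
\item[(i)] $W$ is real analytic;
\item[(ii)] the Hausdorff dimension of the graph of $W$ is $D$.
\end{enumerate}
If $b$ and $\phi$ are fixed and $\phi$ is not constant, then the set of $\lambda\in(1/b,1)$ for which (i) is true is finite.
\end{mainthm}

Analyticity plays no part in our computation of the dimension, so we also obtain the following statement, which appears to be new in this generality.

\begin{corollary}\label{cor:lip}
For every $\Z$-periodic Lipschitz $\phi$, either $W$ is Lipschitz or its graph has Hausdorff dimension $D$. For $\phi(x)=\cos(2\pi x+\theta)$ and for $\phi(x)=\dist(x,\Z)$, the dimension is always $D$.
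\end{corollary}

\medskip
{\bf Historical remarks.}
For the box dimension, the dichotomy goes back to Kaplan, Mallet-Paret and Yorke \cite{KMY} and to Hu and Lau \cite{HL}. Ledrappier \cite{L} used the theory of \cite{LY} to express the dimension of the natural measure on the graph through the dimension of its projections along certain foliations. Combined with transversality estimates, this settled the case $\phi(x)=\cos(2\pi x)$ \cite{BBR,S}; see also Keller \cite{K}. B\'ar\'any, Hochman and Rapaport \cite{BHR} treated the Takagi functions by means of Hochman's inverse theorem for entropy \cite{H}.

We know of three proofs of the Main Theorem. The original one \cite{RS} relies on \cite{HL,L,H}, on a renormalization argument, and on separation estimates that come from analyticity. (Its transversality alternative was later generalized by Gao and Shen \cite{GS}.) Li, Pan, Tong and Xu \cite[Theorem F]{LPTX} allow $\phi\in C^r$, $r>1$. They deduce this from a theorem on surface repellers, whose proof uses Ledrappier--Young theory and a sumset theorem of Wu \cite{Wu}. Liu \cite{Liu} keeps $\phi$ analytic and allows every real $b>1$. For integer $b$, that proof normalizes the Fourier support of $\phi$, establishes a power-law small-ball estimate for the slopes of the foliations, and iterates an averaged projection estimate.

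Each of these proofs thus has a substantial quantitative step, taken either from additive combinatorics or from transversality. We replace that step by the qualitative Proposition~\ref{prop:key}, whose proof takes about a page. The only results we use without proof are textbook ones: Birkhoff's ergodic theorem, martingale convergence, Lebesgue's differentiation theorem, the basic rules for Shannon entropy, and the mass distribution principle.

\medskip
{\bf Main findings.}
Let $\Sigma=\{0,1,\ldots,b-1\}^{\Z_+}$, with the shift $\sigma$ and the uniform Bernoulli measure $\nu$. The interval $[0,1)$ carries Lebesgue measure. Put $\phi'=0$ at the points where $\phi$ is not differentiable. Ledrappier's slopes are given by the bounded Borel function
\begin{equation}\label{eqn:Y}
Y(x,\bj)=-\sum_{n=1}^\infty\gamma^n\phi'\Big(\frac{x+j_1+j_2b+\cdots+j_nb^{n-1}}{b^n}\Big)
\end{equation}
of $x\in[0,1)$ and $\bj=j_1j_2\cdots\in\Sigma$.

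\begin{definition}
Given $b$ and $\lambda$, we call $\phi$ {\em degenerate} if $Y(x,\bi)=Y(x,\bj)$ for almost every $(x,\bi,\bj)\in[0,1)\times\Sigma\times\Sigma$.
\end{definition}

This is an almost everywhere version of the condition (H$^*$) of \cite{RS}. Its negation is all the transversality we need.

\begin{thmA}
If $\phi$ is degenerate, then $W$ is Lipschitz. If in addition $\phi$ is real analytic, then so is $W$.
\end{thmA}

\begin{thmB}
If $\phi$ is not degenerate, then the graph of $W$ has Hausdorff dimension $D$.
\end{thmB}

Here is the idea behind Theorem B. Put
\begin{equation}\label{eqn:Z}
Z(x,\bj)=W(x)-\int_0^xY(t,\bj)\,dt.
\end{equation}
Look at the distribution of the function $Z(\cdot,\bj)$ near its value at a typical $x$, magnified by $\lambda^{-m}$. By martingale convergence, for large $m$ this picture is essentially determined by the digits of $x$ near the $m$-th place. So it is nearly the same for two sequences $\bi$ and $\bj$. Now move $x$ by about $\eps\lambda^m$ inside a level set of $Z(\cdot,\bi)$. The picture for $\bi$ does not change. The picture for $\bj$ is translated by an amount of order $\eps$, since the slopes differ. Hence the picture is translation invariant, that is, it looks like Lebesgue measure.

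Several ingredients are borrowed. The functions $Y$ and $Z$ come from \cite{L}, and Lemma~\ref{lem:transition} is the transition formula of \cite{RS}, which we prove again. The principle that non-trivial level sets and two distinct directions force a projection of full dimension appears in \cite{Wu,LPTX}, where it is proved through sumset growth. Obtaining translation invariance from a reverse martingale and a small drift is in the spirit of Hopf's argument, of the high entropy method \cite{EK}, and above all of the exponential drift of Benoist and Quint \cite{BQ}. The telescoping over scales in \S\ref{subsec:reduction} is a familiar device; compare \cite{HS}, \cite{K} and \cite[\S3]{Liu}. The finiteness argument below is the one in \cite[\S2.1]{Liu}, and its Fourier criterion goes back to \cite{KMY}.

\begin{proof}[Proof of the Main Theorem]
Theorems A and B give (i) or (ii). The two exclude each other because $D>1$.

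For the last assertion, compare Fourier coefficients in the identity
\begin{equation}\label{eqn:functional}
W(x)=\phi(x)+\lambda W(bx).
\end{equation}
For an integer $q$ not divisible by $b$, this gives
$\lambda^{-n}\widehat W(qb^n)=\sum_{k=0}^n\lambda^{-k}\widehat\phi(qb^k)$.
If $W$ is Lipschitz, the left hand side is $O(\gamma^n)$, and therefore
\begin{equation}\label{eqn:zero}
P_q(1/\lambda)=0,\qquad\text{where } P_q(z)=\sum_{k=0}^\infty\widehat\phi(qb^k)z^k.
\end{equation}
For real analytic $\phi$ each $P_q$ is entire, and if $\phi$ is not constant then some $P_q$ is not identically zero. This $P_q$ has finitely many zeros in $[1,b]$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lip}]
The first assertion follows from Theorems A and B. In both examples (\ref{eqn:zero}) fails for $q=1$, so $W$ is not Lipschitz. Indeed, for the cosine $P_1\equiv e^{i\theta}/2$, while for $\dist(x,\Z)$ we have $\widehat\phi(1)<0$ and $\widehat\phi(k)\le0$ for all $k\ge1$.
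\end{proof}

\medskip
{\bf Problems.}
\begin{enumerate}
\item Does the dichotomy of Corollary~\ref{cor:lip} hold when $b$ is not an integer?
\item For non-degenerate $\phi$, is the distribution of $Z(\cdot,\bj)$ absolutely continuous for almost every $\bj$? Our argument gives no rate of convergence and does not decide this.
\end{enumerate}

\medskip
{\bf Organization.}
Theorem A occupies \S\ref{sec:A}. In \S\ref{sec:pre} we reduce Theorem B to a statement about a single scale, Theorem B'. The key proposition is in \S\ref{sec:drift}, and Theorem B' is deduced from it in \S\ref{sec:Bp}.

\section{The degenerate case}\label{sec:A}

Let $\Omega=[0,1)\times\Sigma$, with points $\omega=(x,\bj)$ and product measure $\PP$. Write $x_1,x_2,\ldots$ for the $b$-adic digits of $x$. The baker's map
$$T(x,\bj)=(bx-x_1,\,x_1\bj),\qquad T^{-1}(x,\bj)=\Big(\frac{x+j_1}b,\,\sigma\bj\Big),$$
shifts the sequence $\cdots j_2j_1x_1x_2\cdots$ of independent uniform digits. So it preserves $\PP$ and is ergodic. Viewing $\phi'$ as a function on $\Omega$, we can write (\ref{eqn:Y}) as $Y=-\sum_{n\ge1}\gamma^n\phi'\circ T^{-n}$. Hence, at every point,
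\begin{equation}\label{eqn:Yrec}
Y=\phi'+b\lambda\,Y\circ T.
\end{equation}

\begin{proof}[Proof of Theorem A]
By Fubini's theorem, there is a bounded function $v$ with $Y(x,\bj)=v(x)$ almost everywhere. Extend $v$ periodically. By (\ref{eqn:Yrec}), $v(x)=\phi'(x)+b\lambda v(bx)$ for almost every $x$. Integrating over a period gives $\int_0^1v=0$, since $b\lambda\ne1$. Thus $F(x)=\int_0^xv$ is periodic and Lipschitz, and
$$F(x)=\phi(x)-\phi(0)+\lambda F(bx).$$
Iterating this identity forwards gives $F=W-W(0)$, so $W$ is Lipschitz. Iterating it backwards and using $\lambda^{-n}F(x/b^n)=O(\gamma^n|x|)$ gives
$$W(x)=W(0)-\sum_{n=1}^\infty\lambda^{-n}\big(\phi(x/b^n)-\phi(0)\big).$$
A real analytic $\phi$ extends holomorphically, with bounded derivative, to a strip $|\operatorname{Im}x|<r$. There the $n$-th term of the series is $O(\gamma^n|x|)$, so the sum is holomorphic.
\end{proof}

\section{Preliminaries for the proof of Theorem B}\label{sec:pre}

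\subsection{The transition formula}
The function $Z$ of (\ref{eqn:Z}) is bounded and Borel on $\Omega$, and continuous in $x$.

\begin{lemma}\label{lem:transition}
For each $n\ge0$, the function $Z-\lambda^nZ\circ T^n$ depends only on $(\bj,x_1,\ldots,x_n)$.
\end{lemma}

\begin{proof}
Fix $\bj$ and $x_1$. By (\ref{eqn:functional}),
$$Z-\lambda Z\circ T=\phi(x)-\int_0^xY(t,\bj)\,dt+\lambda\int_0^{bx-x_1}Y(t,x_1\bj)\,dt.$$
This is a Lipschitz function of $x\in[x_1/b,(x_1+1)/b)$, and by (\ref{eqn:Yrec}) its derivative vanishes almost everywhere. This proves the case $n=1$, and the general case follows by iteration.
\end{proof}

\subsection{Reduction to a single scale}\label{subsec:reduction}
For $\omega=(x,\bj)$ and $m\ge0$, let
$$N_m(\omega)=\operatorname{Leb}\{x'\in[0,1):|Z(x',\bj)-Z(x,\bj)|\le\lambda^m\}.$$
These numbers lie in $(0,1]$ and do not increase with $m$.

\begin{thmBp}
If $\phi$ is not degenerate, then for $\PP$-almost every $\omega$,
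$$\limsup_{m\to\infty}\frac{N_{m+1}(T^{-m}\omega)}{N_m(T^{-m}\omega)}\le\lambda.$$
\end{thmBp}

\begin{proof}[Proof of Theorem B, assuming Theorem B']
For each $\bj$, the graphs of $W$ and $Z(\cdot,\bj)$ over $[0,1)$ differ by a bi-Lipschitz shear. As $W$ is periodic, it is enough to show that the second graph has dimension $D$ for one $\bj$. By Lemma~\ref{lem:transition}, $Z(\cdot,\bj)$ oscillates by $O(\lambda^n)$ on each $b$-adic interval of length $b^{-n}$. So its graph is covered by $O(b^{2n}\lambda^n)=O(b^{nD})$ squares of side $b^{-n}$, and has dimension at most $D$.

For the lower bound, fix $s\in(0,1)$. By Theorem B', there is $L$ such that
$$G=\{\omega:N_{m+1}(T^{-m}\omega)\le\lambda^sN_m(T^{-m}\omega)\text{ for all }m\ge L\}$$
satisfies $\PP(G)>s$. If $m\ge L$ and $T^{n+m}\omega\in G$, then $N_{m+1}(T^n\omega)\le\lambda^sN_m(T^n\omega)$. Define $k=k(n)$ by $\lambda^{k+1}<\gamma^n\le\lambda^k$, so that $k/n$ has a positive finite limit. Apply Birkhoff's theorem at the times $n+L$ and $n+k$. For almost every $\omega$, the number of $m\in[L,k)$ with $T^{n+m}\omega\in G$ is $k\PP(G)+o(k)$, which eventually exceeds $sk$. Hence
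\begin{equation}\label{eqn:Nk}
N_k(T^n\omega)\le\lambda^{s^2k}\le\lambda^{-1}\gamma^{s^2n}\qquad\text{for all large }n.
\end{equation}

Choose $\bj$, $n_0$ and a set $X\subset[0,1)$ of positive measure such that (\ref{eqn:Nk}) holds for $\omega=(x,\bj)$ whenever $x\in X$ and $n\ge n_0$. Let $\mu$ be the image of $\operatorname{Leb}|_X$ under $x\mapsto(x,Z(x,\bj))$. Let $Q$ be a half-open $b$-adic square of side $b^{-n}$, $n\ge n_0$, containing $(x,Z(x,\bj))$ for some $x\in X$. If $(x',Z(x',\bj))\in Q$, then $x$ and $x'$ share their first $n$ digits, and Lemma~\ref{lem:transition} gives
$$|Z(T^n(x',\bj))-Z(T^n(x,\bj))|\le\lambda^{-n}b^{-n}=\gamma^n\le\lambda^k.$$
Therefore
$$\mu(Q)\le b^{-n}N_k(T^n(x,\bj))\le\lambda^{-1}b^{-n(1+s^2(D-1))}.$$
A set of diameter at most $b^{-n}$ meets at most four $b$-adic squares of that side. By the mass distribution principle, the dimension is at least $1+s^2(D-1)$. Let $s\to1$.
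\end{proof}

\section{Moving along level sets}\label{sec:drift}

\subsection{The level sets are not trivial}
Let $\cA_n$ be the $\sigma$-algebra on $\Omega$ generated by $(\bj,x_1,\ldots,x_n,Z)$, and put
$$\beta=x-\E(x\,|\,\cA_0).$$
By Lemma~\ref{lem:transition}, $\cA_n=T^{-n}\cA_0$. Since $x-b^{-n}(x\circ T^n)$ depends only on $x_1,\ldots,x_n$, it follows that
\begin{equation}\label{eqn:beta}
x-\E(x\,|\,\cA_n)=b^{-n}\beta\circ T^n.
\end{equation}
The next lemma says that $\bj$ and $Z$ do not determine $x$. The reason is that there are $b^n$ words of length $n$, whereas $Z$ takes only $O(\lambda^{-n})$ values at resolution $\lambda^n$.

\begin{lemma}\label{lem:beta}
$\|\beta\|_1>0$.
\end{lemma}

\begin{proof}
Suppose that $\beta=0$ almost everywhere. Then $H(x_1\,|\,\bj,Z)=0$, where $H$ denotes Shannon entropy. Fix $\eps>0$ with $2\eps<\log(b\lambda)$. By martingale convergence, there is a finite partition $\cQ$ of $\R$ into intervals, whose endpoints are not atoms of the law of $Z$, such that $H(x_1\,|\,\bj,\cQ(Z))<\eps$. Here $\cQ(y)$ is the interval containing $y$. Put $\xi_k=\cQ(Z\circ T^k)$. Since $T$ preserves $\PP$,
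$$H(x_{k+1}\,|\,\bj,x_1,\ldots,x_k,\xi_k)<\eps\qquad\text{for all }k\ge0.$$

Let $\zeta_n=\lfloor\lambda^{-n}Z\rfloor$. By Lemma~\ref{lem:transition}, the data $(\bj,x_1,\ldots,x_k,\zeta_n)$ confine $Z\circ T^k$ to an interval of length $\lambda^{n-k}$. They determine $\xi_k$ unless this interval contains an endpoint of $\cQ$. The probability of that event is at most $\PP(\dist(Z,\partial\cQ)\le\lambda^{n-k})$, which tends to $0$ as $n-k\to\infty$. So there is $L$ such that
$$H(\xi_k\,|\,\bj,x_1,\ldots,x_k,\zeta_n)<\eps\qquad\text{whenever }n-k\ge L.$$
As $\zeta_n$ takes $O(\lambda^{-n})$ values, the chain rule and the last two inequalities give
\begin{align*}
n\log b=H(x_1,\ldots,x_n\,|\,\bj)&\le H(\zeta_n)+\sum_{k=0}^{n-1}H(x_{k+1}\,|\,\bj,x_1,\ldots,x_k,\zeta_n)\\
&\le n\log(1/\lambda)+O(1)+2\eps n+L\log b.
\end{align*}
For large $n$ this contradicts the choice of $\eps$.
\end{proof}

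\subsection{Two independent pasts}
In this subsection we work on the probability space $\widetilde\Omega=[0,1)\times\Sigma\times\Sigma$ of triples $(x,\bi,\bj)$, and write
$$\omega=(x,\bj),\qquad\omega'=(x,\bi).$$
Both $\omega$ and $\omega'$ have law $\PP$.

\begin{lemma}\label{lem:mixing}
Let $f,g:\Omega\to\R$ and $h:\widetilde\Omega\to\R$ be bounded and measurable. Then
\begin{enumerate}
\item $\|f(T^m\omega)-f(T^m\omega')\|_1\to0$ as $m\to\infty$;
\item $\|f(T^m\omega)\,g(T^n\omega')\,h\|_1\to\|f\|_1\|g\|_1\|h\|_1$ as $n\to\infty$ and $m-n\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each of $f,g,h$ is an $L^1$ limit of functions of finitely many digits with the same bound. Since $T$ preserves $\PP$, we may therefore assume that they depend only on the first $L$ digits of each argument. For $m\ge L$, $f(T^m\omega)$ and $f(T^m\omega')$ are then the same function of $x_{m-L+1},\ldots,x_{m+L}$. For $n\ge2L$ and $m-n\ge2L$, the three factors in (2) depend on disjoint sets of digits, so they are independent.
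\end{proof}

\begin{proposition}[Key Proposition]\label{prop:key}
Assume that $\phi$ is not degenerate. Let $u_m:\R\times\Sigma\to\R$, $m\ge0$, be Borel functions which are $C^2$ in the first variable, with $|u_m|,|u_m'|,|u_m''|\le C$ for a constant $C$. Suppose that $U,V:\Omega\to\R$ satisfy, for all $m$ and all $\omega=(x,\bj)$,
\begin{equation}\label{eqn:UV}
U(T^m\omega)=u_m(\lambda^{-m}Z(\omega),\bj),\qquad V(T^m\omega)=u_m'(\lambda^{-m}Z(\omega),\bj).
\end{equation}
Then $V=0$ almost everywhere.
\end{proposition}

\begin{proof}
Note that $U$ and $V$ are bounded and Borel. Put $h=Y(\omega')-Y(\omega)$, so that $\|h\|_1>0$ by assumption. For a bounded function $f$ on $\widetilde\Omega$, let
$$\Delta_nf=f-\E\big(f\,\big|\,\bi,\bj,x_1,\ldots,x_n,Z(\omega')\big).$$
This measures the variation of $f$ along a level set of $Z(\cdot,\bi)$ within a $b$-adic interval of length $b^{-n}$. The operator $\Delta_n$ is a projection, of norm at most $2$ on $L^1$ and on $L^\infty$. It annihilates functions of the conditioning variables and commutes with multiplication by them.

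\smallskip
{\em Step 1: the variation of $Z(\omega)$.} We claim that
\begin{equation}\label{eqn:drift}
|b^n\Delta_nZ(\omega)|\le2\|h\|_\infty,\qquad\lim_{n\to\infty}\big\|b^n\Delta_nZ(\omega)-\beta(T^n\omega')\,h\big\|_1=0.
\end{equation}
Let $a=b^{-n}\lfloor b^nx\rfloor$. Since $Z(\omega)=Z(\omega')+\int_0^xh(t,\bi,\bj)\,dt$, we have
$$\Delta_nZ(\omega)=\Delta_n\int_a^xh(t,\bi,\bj)\,dt,$$
which gives the first assertion. Let $h_n$ be the mean of $h(\cdot,\bi,\bj)$ over $[a,a+b^{-n})$. By Lebesgue's differentiation theorem and bounded convergence, both
$$h_n-h\qquad\text{and}\qquad b^n\Big(\int_a^xh(t,\bi,\bj)\,dt-(x-a)h_n\Big)$$
tend to $0$ in $L^1$. As $\bj$ is independent of $\omega'$, (\ref{eqn:beta}) gives
$$b^n\Delta_n\big((x-a)h_n\big)=b^nh_n\Delta_nx=\beta(T^n\omega')\,h_n.$$
The second assertion follows.

\smallskip
{\em Step 2: Taylor expansion.} Fix $\eps\in(0,1)$. For each $m$, let $n=n(m)$ be the integer for which
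$$\delta:=\lambda^{-m}b^{-n}\in(\eps/b,\eps].$$
Then $n/m\to\log_b(1/\lambda)\in(0,1)$, so both $n$ and $m-n$ tend to infinity with $m$. Put $A=\lambda^{-m}Z(\omega)$, and let $\bar A=A-\Delta_nA$ be its conditional expectation. By (\ref{eqn:drift}), $\Delta_nA=\delta\,b^n\Delta_nZ(\omega)=O(\delta)$. Here and below the implied constants depend only on $C$ and $\|h\|_\infty$. By (\ref{eqn:UV}),
\begin{align*}
U(T^m\omega)&=u_m(\bar A,\bj)+u_m'(\bar A,\bj)\,\Delta_nA+O(\delta^2),\\
V(T^m\omega)&=u_m'(\bar A,\bj)+O(\delta).
\end{align*}
Applying $\Delta_n$ to the first line and then using the second, we obtain
\begin{equation}\label{eqn:chain}
\Delta_n\big[U(T^m\omega)\big]=\delta\,V(T^m\omega)\,b^n\Delta_nZ(\omega)+O(\delta^2).
\end{equation}

\smallskip
{\em Step 3: comparison with the other past.} By (\ref{eqn:UV}), $U(T^m\omega')$ is a function of $\bi$ and $Z(\omega')$, so $\Delta_n[U(T^m\omega')]=0$. Subtract this from (\ref{eqn:chain}) and divide by $\delta$:
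$$\big\|V(T^m\omega)\,b^n\Delta_nZ(\omega)\big\|_1\le\frac{2b}\eps\,\big\|U(T^m\omega)-U(T^m\omega')\big\|_1+O(\eps).$$
Let $m\to\infty$. By (\ref{eqn:drift}) and Lemma~\ref{lem:mixing},
$$\|V\|_1\,\|\beta\|_1\,\|h\|_1\le O(\eps).$$
Since $\eps$ is arbitrary, $\|h\|_1>0$, and $\|\beta\|_1>0$ by Lemma~\ref{lem:beta}, we conclude that $\|V\|_1=0$.
\end{proof}

\section{Proof of Theorem B'}\label{sec:Bp}

Assume that $\phi$ is not degenerate. Let $p$ be the standard Gaussian density, and give $\Omega\times\R$ the probability measure $d\PP(\omega)\,p(t)\,dt$. Put
$$Z_m=\lambda^{-m}Z\circ T^{-m},$$
and let $\cF_m$ be the $\sigma$-algebra (not completed) generated by $Z_m+t$ and $\sigma^m\bj$. By Lemma~\ref{lem:transition},
$$Z_{m+1}-Z_m=\lambda^{-m-1}(Z-\lambda Z\circ T)\circ T^{-m-1}$$
is a function of $j_{m+1}$ and $\sigma^{m+1}\bj$, that is, of $\sigma^m\bj$. Hence $\cF_{m+1}\subset\cF_m$. Let $\cF_\infty=\bigcap_m\cF_m$.

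\begin{lemma}\label{lem:tail}
The variable $t$ is independent of $\cF_\infty$.
\end{lemma}

\begin{proof}
Let $S$ be the indicator function of a set in $\cF_\infty$. For each $m$ there is a Borel function $f_m:\R\times\Sigma\to\{0,1\}$ with $S(\omega,t)=f_m(Z_m(\omega)+t,\sigma^m\bj)$ everywhere. Replacing $\omega$ by $T^m\omega$, we get
$$S(T^m\omega,t)=f_m(\lambda^{-m}Z(\omega)+t,\bj).$$
Given $\chi\in C_c^\infty(\R)$, define $u_m(y,\bj)=\int f_m(z,\bj)\chi(z-y)\,dz$ and
$$U(\omega)=\int S(\omega,t)\chi(t)\,dt,\qquad V(\omega)=-\int S(\omega,t)\chi'(t)\,dt.$$
Then (\ref{eqn:UV}) holds, and $|u_m^{(k)}|\le\|\chi^{(k)}\|_{L^1(\R)}$ for $k=0,1,2$. By Proposition~\ref{prop:key}, $V=0$ almost everywhere. Thus $\bar S(t)=\int S(\omega,t)\,d\PP(\omega)$ satisfies $\int\bar S\chi'\,dt=0$ for every $\chi$. It follows that $\bar S=\E(S\,|\,t)$ is almost everywhere constant, which is the asserted independence.
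\end{proof}

\begin{proof}[Proof of Theorem B']
Given $\sigma^m\bj$, the first coordinate of $T^{-m}\omega$ is uniform in $[0,1)$. So the conditional law $\rho_m$ of $Z_m$ is the image of Lebesgue measure under $x'\mapsto\lambda^{-m}Z(x',\sigma^m\bj)$. With $B(y,r)=[y-r,y+r]$, we have
\begin{equation}\label{eqn:Nrho}
N_{m+1}(T^{-m}\omega)=\rho_m(B(Z_m,\lambda)),\qquad N_m(T^{-m}\omega)=\rho_m(B(Z_m,1)).
\end{equation}
For bounded Borel $f:\R\to\R$, Bayes' formula reads
$$\E\big(f(t)\,\big|\,\cF_m\big)=\frac{\int(fp)(Z_m+t-y)\,d\rho_m(y)}{\int p(Z_m+t-y)\,d\rho_m(y)}.$$
By the reverse martingale convergence theorem, the left hand side converges almost surely to $\E(f(t)\,|\,\cF_\infty)$, and this equals $\int fp$ by Lemma~\ref{lem:tail}. For $f=\mathbf 1_{[-r,r]}/p$, the numerator is $\rho_m(B(Z_m+t,r))$ and the limit is $2r$. The denominator does not depend on $r$. So for each $\eps\in(0,1)$ and almost every $(\omega,t)$,
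$$\lim_{m\to\infty}\frac{\rho_m(B(Z_m+t,\lambda+\eps))}{\rho_m(B(Z_m+t,1-\eps))}=\frac{\lambda+\eps}{1-\eps}.$$
By Fubini's theorem, for almost every $\omega$ this holds for some $t$ with $|t|<\eps$. For such $t$,
$$B(Z_m,\lambda)\subset B(Z_m+t,\lambda+\eps),\qquad B(Z_m,1)\supset B(Z_m+t,1-\eps).$$
By (\ref{eqn:Nrho}), the upper limit in Theorem B' is therefore at most $(\lambda+\eps)/(1-\eps)$ almost everywhere. Letting $\eps\to0$ along a sequence completes the proof.
\end{proof}

\end{document}
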